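\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathcal{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\nod}{\mathcal{N}}
\newcommand{\gfr}{\mathfrak{g}}
\newcommand{\ft}{\widetilde{f}}

\begin{document}

\title{Multiple nodal crossings of monochromatic random waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The random plane wave and the random spherical harmonics are shown to have any
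prescribed number of disjoint macroscopic nodal crossings, with probability
bounded below uniformly in the scale. This holds for annuli of every ratio and,
in the plane, for half-annuli and for every non-square rectangle in its short
direction. These fields have neither positive correlations nor an integrable
covariance. In their place the proof uses Ramsey's theorem, applied to a
representation of the wave as a moving average in the polar angle.
\end{abstract}

\maketitle

\section{Introduction}

The laws of Nazarov and Sodin \cite{NS,NS2} and of Sarnak and Wigman \cite{SW}
describe those nodal components of a random band limited function whose size is
comparable to the wavelength. The tails of these laws are governed by much
larger components. For those, the guiding prediction is due to Bogomolny and
Schmit \cite{BS}: from far away, the nodal picture of a two-dimensional
monochromatic wave should look like critical percolation.

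A rigorous theory of this kind starts from lower bounds for crossing
probabilities that do not deteriorate with the scale. Beffara and Gayet
\cite{BG} obtained such bounds for fields with positive, rapidly decaying
covariance, and \cite{BMW1} treats Kostlan's ensemble. These arguments, like the
general theory in \cite{KT}, rest on positive association (the FKG inequality),
which fails for monochromatic waves. Without it there are perturbative results
for lattice models \cite{BG2}, and the theorem of Muirhead, Rivera and
Vanneuville \cite{MRV} that the critical level of the random plane wave is zero.
The method of \cite{MRV} moves the level, and so does not reach the nodal set
itself. This paper gives scale-free lower bounds at the nodal level, for
arbitrarily many crossings.

\subsection{Monochromatic random waves}

Let $\gfr$ be the random plane wave, the smooth centred Gaussian field on $\R^2$
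with covariance $J_0(|x-y|)$. Up to scaling it is the field $\gfr_{2,1}$ of
\cite{SW}. We treat together two families $f=f_T$ of centred Gaussian fields on
a surface $\M$, indexed by a large frequency $T$:
\begin{enumerate}
\item[(P)] $\M=\R^2$ and $f(x)=\gfr(Tx)$;
\item[(S)] $\M=\Sc^2$ is the round sphere, $T=\ell$ is an integer, and $f$ is
the random spherical harmonic of degree $\ell$, whose covariance is the Legendre
polynomial $P_\ell(\langle x,y\rangle)$.
\end{enumerate}
In both cases the law of $f$ is invariant under the isometries of $\M$ and under
$f\mapsto -f$. The covariance oscillates, and decays only like the inverse
square root of the distance in wavelengths.

\subsection{The nodal set and its crossings}

Write $V(f)=f^{-1}(0)$, and $B(x,r)$ for a closed geodesic ball. A \emph{nodal
arc} is a simple arc contained in $V(f)$. For $r<r'$ let
\[
\nod(f;x,r,r')
\]
be the largest number of pairwise disjoint nodal arcs joining $B(x,r)$ to
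$\partial B(x,r')$. The nodal domains of $f$ \emph{in} a ball $D$ are the
components of $D\setminus V(f)$.

\subsection{Statement of the main result}

Throughout, $r_0=1/50$.

\begin{theorem}\label{thm:main}
Let $f$ be as in {\rm(P)} or {\rm(S)}, let $x_0\in\M$, and let $k\ge1$.
\begin{enumerate}
\item For every $0<\epsilon<r_0$ there is $c=c(k,\epsilon)>0$ such that, for all
large $T$,
\[
\prob\big\{\nod(f;x,\epsilon,r_0)\ge k\ \text{ for every } x\in B(x_0,r_0)\big\}\ge c .
\]
\item There is $c=c(k)>0$ such that, for all large $T$, with probability at
least $c$ the function $f$ has at least $k$ nodal domains in $B(x_0,1)$ of
diameter at least $r_0$.
\end{enumerate}
\end{theorem}

The point is that $c$ does not depend on $T$, although each arc or domain
counted extends over a distance of order $T$ wavelengths. Part (2) is the
counterpart for waves of Aizenman's theorem \cite{Ai} that critical planar
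percolation has any given number of spanning clusters with non-vanishing
probability.

\subsection{Applications}

For the plane wave itself we obtain the following bounds. The first two say that
alternating arm events of every order, in the plane and in a half-plane, have
probability bounded below at each fixed ratio of scales.

\begin{corollary}\label{cor:plane}
Let $k\ge1$, $K>1$ and $0<a<1$. There are $c,R_0>0$ such that, for all
$R\ge R_0$, each of the following events has probability at least $c$.
\begin{enumerate}
\item $\nod(\gfr;x,R,KR)\ge k$ for every $x\in B(0,KR)$.
\item There are $k$ disjoint nodal arcs of $\gfr$ in the closed upper half-plane
joining $B(0,R)$ to $\partial B(0,KR)$.
\item There are $k$ disjoint nodal arcs of $\gfr$ in $[0,aR]\times[0,R]$ joining
its left side to its right side.
\end{enumerate}
\end{corollary}

\begin{remark}[What is not proved]
These results fall short of the main conjectures on the plane wave. We do not
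prove (3) for $a\ge1$, so this is not the full Russo--Seymour--Welsh property.
Nor do we prove that the nodal lines of $\gfr$ are bounded. That is conjectured
in \cite{MRV}, is known under positive correlations \cite{Al}, and is tied by
\cite{BMW2} to the question in \cite{SW} of whether the limiting connectivity
law has mean $2$. Finally, our constants are reciprocals of Ramsey-type numbers,
far below the order $\exp(-Ck^2)$ suggested by \cite{Ai}.
\end{remark}

\subsection{Outline of the paper}

A monochromatic wave is a superposition of independent beams, each concentrated
near a geodesic. Translations do not decouple it, because a beam parallel to the
translation stays in view for ever. Rotations about a point outside the region
of interest behave better: every geodesic can be rotated until it misses that
region. Section \ref{sec:ma} turns this into the statement that on a polar
sector $f$ is, up to a negligible error, a moving average of white noise in the
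angle, with range bounded independently of $T$.

Section \ref{sec:arms} exploits this. Rotate $f$ repeatedly by a small fixed
angle, changing its sign at each step, and record each time the signs of the
long paths issuing from a fixed short circular arc. The record is a block factor
of an i.i.d.\ sequence. By a theorem of Alon and Feldheim \cite{AF}, it is
constant over any given number of steps with probability bounded below, however
complicated the block map may be. Planar duality forces one long path to exist.
A constant record then copies it along the circle with alternating signs, and
section \ref{sec:proof} finds the nodal arcs between the copies. Section
\ref{sec:conv} collects the standard tools.

\section{Basic conventions}\label{sec:conv}

Fix an origin $o\in\M$ and geodesic polar coordinates $(\rho,\varphi)$. The
metric is $d\rho^2+S(\rho)^2d\varphi^2$, with $S(\rho)=\rho$ in case (P) and
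$S(\rho)=\sin\rho$ in case (S). The \emph{polar distance} between two points is
$\max(|\rho-\rho'|,|\varphi-\varphi'|)$. The letter $C$ denotes constants
independent of $T$. A property holds with probability at least $c$ if it holds
on an event of that probability. By Bulinskaya's lemma
\cite[Proposition 6.11]{AW}, almost surely $0$ is a regular value of $f$, and of
its restriction to any given circle.

\subsection{Two combinatorial facts}

The first is the theorem on constant runs from \cite{AF}; see also \cite{HSW}.
We include a short proof by Ramsey's theorem, whose use against local rules is
familiar from distributed computing \cite{NSt}.

\begin{lemma}[Constant runs]\label{lem:runs}
Given integers $m,r,N\ge1$ there is $p(m,r,N)>0$ with the following property.
Let $U_0,U_1,\ldots$ be i.i.d.\ random elements of any measurable space, let $G$
be a measurable function taking at most $r$ values, and put
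$X_j=G(U_j,\ldots,U_{j+m-1})$. Then
\[
\prob\{X_0=X_1=\cdots=X_N\}\ge p(m,r,N).
\]
\end{lemma}

\begin{proof}
Put $n=N+m$. By Ramsey's theorem there is $M=M(m,r,n)$ such that, for every
$r$-colouring of the $m$-subsets of $\{0,\ldots,M-1\}$, some $n$-subset is
homogeneous, meaning that all its $m$-subsets have one colour. Colour
$\{i_1<\cdots<i_m\}$ by $G(U_{i_1},\ldots,U_{i_m})$. All $n$-subsets have the
same probability of being homogeneous, so this probability is at least
$\binom{M}{n}^{-1}$. If $\{0,\ldots,n-1\}$ is homogeneous, then
$X_0=\cdots=X_N$.
\end{proof}

The second fact is that the game of Y has no draws \cite[\S1.2]{KP}.

\begin{lemma}\label{lem:Y}
Call two points of $\Z^2$ adjacent if they differ by $\pm(1,0)$, $\pm(0,1)$ or
$\pm(1,-1)$. In every $2$-colouring of the triangle
$\{(a,b)\in\Z^2: a,b\ge0,\ a+b\le n\}$, some connected set of one colour meets
all three sides.
\end{lemma}

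\subsection{Stability}

We need a version of the stability principle of Nazarov and Sodin \cite{NS,NS2}
that respects a boundary circle.

\begin{lemma}\label{lem:stable}
Fix $\rho_*\in[\frac34,1]$ and let $Q=\{\frac12\le\rho\le\rho_*\}$. With
probability tending to $1$ as $T\to\infty$, the following hold.
\begin{enumerate}
\item $\|f\|_{C^2(Q)}\le T^5$, the derivatives being taken in $(\rho,\varphi)$.
\item Let $s=\pm1$, and let $\gamma$ be a path in $\{\frac58\le\rho\le\rho_*\}$
that starts on the circle $\rho=\rho_*$ and on which $sf\ge -T^{-51}$. Then there
is a path $\gamma'$ in $Q$ that starts on the same circle, on which $sf>0$, and
which is pointwise within polar distance $C/T$ of $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\E\|f\|_{H^4(Q)}^2\le CT^8$. In case (P) this holds because a
derivative of order $m$ has variance at most $T^{2m}$, and in case (S) it
follows from the eigenvalue equation. Sobolev's and Markov's inequalities give
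(1) with probability $1-O(T^{-2})$.

Put $\lambda=\rho_*-\rho\in[0,1]$, and define on $Q$
\[
Z=(\lambda\,\partial_\rho f,\ \partial_\varphi f),\qquad H=(f,Z),\qquad \beta=T^{-22}.
\]
We claim that $|H|>\beta$ throughout $Q$, with probability tending to $1$. By
isotropy, at each point of $Q$ the variables $f$, $\partial_\rho f$ and
$\partial_\varphi f$ are independent, and for large $T$ each has variance at
least $1$. Hence, at that point,
\[
\prob\{|H|\le2\beta\}\le C\beta^2\min(1,\beta/\lambda)\le C\beta^{5/2}\lambda^{-1/2},
\]
and the expected area of $\{|H|\le2\beta\}$ is at most $C\beta^{5/2}$. On the
event (1) the map $H$ is $CT^5$-Lipschitz, so a single point with $|H|\le\beta$
makes this area at least $\beta^2T^{-10}/C$. The probability of that is at most
$C\beta^{1/2}T^{10}=C/T$, which proves the claim.

Assume now (1) and $|H|>\beta$. By symmetry we may take $s=1$. Put $\tau=T^{-6}$
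and, in the coordinates $(\rho,\varphi)$, move each point $z$ of $\gamma$ to
$z'=z+\tau Z(z)$. The displacement is at most $C/T$. Moreover
$\lambda(z')=\lambda(z)(1-\tau\partial_\rho f(z))$, so the new path lies in $Q$
and starts on the circle $\rho=\rho_*$. Since $0\le\lambda\le1$ we have
$\langle\nabla f,Z\rangle\ge|Z|^2$, and Taylor's formula gives
\[
f(z')\ge f(z)+\tau|Z(z)|^2-CT^5\tau^2|Z(z)|^2\ge f(z)+\tfrac12\tau|Z(z)|^2 .
\]
This is positive if $f(z)>0$. Otherwise $|f(z)|\le T^{-51}$, so
$|Z(z)|^2\ge\beta^2/2$, and $f(z')\ge -T^{-51}+T^{-50}/4>0$.
\end{proof}

\section{Moving averages in the angle}\label{sec:ma}

\subsection{Statement of the representation}

That $f$ is a moving average around the circle is not surprising, since its law
is rotation invariant. The content of the next proposition is that the kernel
can be chosen to be negligible on an arc of fixed length, so that the circle can
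be cut there.

\begin{proposition}\label{prop:ma}
For each $T$ there are a $\sigma$-finite measure space $(Y,\mu)$ and a real
function $q(\rho,y,u)$, $2\pi$-periodic in $u$, such that
\begin{equation}\label{eq:cov}
\E[f(\rho,\varphi)f(\rho',\varphi')]
=\int_Y\int_0^{2\pi}q(\rho,y,t-\varphi)\,q(\rho',y,t-\varphi')\,dt\,d\mu(y),
\end{equation}
and such that, for every $A>0$, uniformly in $\frac12\le\rho\le1$,
\begin{equation}\label{eq:silent}
\int_Y\int_{|u-\pi|\le1/2}q(\rho,y,u)^2\,du\,d\mu(y)=O_A(T^{-A}).
\end{equation}
\end{proposition}

We make two reductions. First, it is enough to find a complex kernel $b$ that
satisfies \eqref{eq:cov} with the second factor conjugated. One then takes two
copies of $Y$, carrying the real and the imaginary part of $b$. Second, the arc
of length $1$ on which $b$ is negligible may have a centre $u(y)$ that depends
on $y$, provided it does not depend on $\rho$. Indeed, replacing $b(\rho,y,u)$
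by $b(\rho,y,u+u(y)-\pi)$ leaves the integral over a period unchanged. In both
cases $b$ will come from a standard family of coherent states.

\subsection{Proof of Proposition \ref{prop:ma} in the plane}

Fix a smooth real function $w$ supported in $[-\frac12,\frac12]$, with
$\int w^2=1$. Take $Y=\R$, $d\mu=T\,dy/4\pi^2$, and
\[
b(\rho,y,u)=\int_\R w(s)\exp\big(iT(\rho\cos(u+s)-ys)\big)\,ds .
\]
Let $x,x'$ have polar coordinates $(\rho,\varphi)$, $(\rho',\varphi')$, and put
$e(t)=(\cos t,\sin t)$. By Plancherel's theorem,
\[
\int_\R b(\rho,y,t-\varphi)\overline{b(\rho',y,t-\varphi')}\,d\mu(y)
=\frac1{2\pi}\int_\R w(s)^2e^{iT\langle x-x',e(t+s)\rangle}\,ds .
\]
The integral of the right side over $t\in[0,2\pi]$ is $J_0(T|x-x'|)$, which is
\eqref{eq:cov}.

Put $u(y)=\pi/2$ for $y\ge0$ and $u(y)=-\pi/2$ for $y<0$. Suppose that
$|u-u(y)|\le\frac12$, $|s|\le\frac12$ and $\frac12\le\rho\le1$. The phase
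$\psi(s)=\rho\cos(u+s)-ys$ then satisfies
\[
|\psi'(s)|=|\rho\sin(u+s)+y|\ge\tfrac12\cos1+|y|\ge\tfrac14+|y|,
\]
and its higher derivatives are bounded by $1$. Repeated integration by parts
gives $|b|\le C_A\big(T(1+|y|)\big)^{-A}$ for every $A$, and \eqref{eq:silent}
follows. \qed

\subsection{Proof of Proposition \ref{prop:ma} on the sphere}

For $\nu\in\Sc^2$ choose a positively oriented orthonormal basis
$(e_1,e_2,\nu)$ of $\R^3$, and let
\[
b_\nu(x)=\langle x,e_1+ie_2\rangle^{\ell}
\]
be the Gaussian beam along the great circle orthogonal to $\nu$. It is a
spherical harmonic of degree $\ell$, and
$|b_\nu(x)|^2=(1-\langle x,\nu\rangle^2)^\ell$. Another choice of basis
multiplies it by a constant of modulus one. The kernel
$\int b_\nu(x)\overline{b_\nu(x')}\,d\nu$ is therefore invariant under $SO(3)$.
As a function of $x$ it is a harmonic of degree $\ell$, zonal about $x'$, so it
equals $\kappa_\ell P_\ell(\langle x,x'\rangle)$, where
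\[
\kappa_\ell=2\pi\int_{-1}^1(1-s^2)^\ell\,ds\ge\frac{4\pi}{\ell+1}.
\]

Give $\nu$ polar coordinates $(y,t)$, and let $e_1,e_2$ be the unit vectors
along $\partial_y\nu$ and $\partial_t\nu$. This choice commutes with the
rotations about $o$, so $b_\nu(x)$ has the form $b(\rho,y,t-\varphi)$. Thus
\eqref{eq:cov} holds with $Y=(0,\pi)$ and $d\mu=\kappa_\ell^{-1}\sin y\,dy$.

Put $u(y)=0$ for $y\le\pi/2$ and $u(y)=\pi$ for $y>\pi/2$. With $u=t-\varphi$,
\[
\langle x,\nu\rangle=\cos\rho\cos y+\sin\rho\sin y\cos u .
\]
If $|u-u(y)|\le\frac12$ and $\frac12\le\rho\le1$, the two terms have the same
sign, and so
\[
|\langle x,\nu\rangle|\ge\min\big(\cos1,\ \sin\tfrac12\cos\tfrac12\big)\,(|\cos y|+\sin y)\ge0.4 .
\]
The integral in \eqref{eq:silent} is then at most $(\ell+1)\,0.84^\ell$. \qed

\section{Alternating arms}\label{sec:arms}

\subsection{Statement of the result}

Let $L$ be a positive multiple of $8$, kept fixed as $T\to\infty$. Put
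\[
\mathcal R_L=[\tfrac34,1]\cap\tfrac1L\Z,\qquad N=\tfrac38L .
\]

\begin{theorem}\label{thm:arms}
There is $c(L)>0$ such that, for all large $T$, the following holds with
probability at least $c(L)$. For each $\rho_*\in\mathcal R_L$ there are a sign
$s$ and paths $\gamma_0,\ldots,\gamma_N$ in $B(o,\rho_*)$ such that, for every
$j$:
\begin{enumerate}
\item $\gamma_j$ starts at a point $(\rho_*,\varphi_j)$ with
$|L\varphi_j-j-\frac12|\le1$;
\item $\gamma_j$ leaves the ball of radius $1/20$ about its starting point;
\item $s(-1)^jf>0$ on $\gamma_j$.
\end{enumerate}
\end{theorem}

\subsection{Reduction to a lattice statement}

Let $W$ be a real white noise on $Y\times\R$ with intensity $d\mu\,dt$, and put
$\widetilde q(\rho,y,u)=q(\rho,y,u)\mathbf 1_{\{|u|<\pi-1/2\}}$ for $u\in\R$. By
\eqref{eq:cov} we may realize $f$ as the smooth version of
\[
f(\rho,\varphi)=\int_{Y\times[\frac14-\pi,\frac14+\pi)}q(\rho,y,t-\varphi)\,dW(y,t).
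\]
On the same probability space define, for all real $\varphi$,
\[
\ft(\rho,\varphi)=\int_{Y\times\R}\widetilde q(\rho,y,t-\varphi)\,dW(y,t).
\]
This field lives on the universal cover of the annulus. If
$|\varphi-\frac14|\le\frac12$, the interval $|t-\varphi|<\pi-\frac12$ lies
inside $[\frac14-\pi,\frac14+\pi)$, and what remains of the latter corresponds,
modulo $2\pi$, to the arc in \eqref{eq:silent}. Hence
\begin{equation}\label{eq:close}
\E\big[(f-\ft)(\rho,\varphi)^2\big]=O_A(T^{-A}),
\qquad \tfrac12\le\rho\le1,\quad -\tfrac14\le\varphi\le\tfrac34 .
\end{equation}
In particular, for large $T$ the value of $\ft$ at such a point has positive
variance, and so is almost surely non-zero.

\begin{definition}
Let $h=1/(L\lceil T^{60}\rceil)$ and $I_j=[j/L,(j+1)/L)$. A \emph{site} is a
point $(\rho,\varphi)\in h\Z^2$ with $\frac58\le\rho\le1$. Let $F$ be a function
on the sites, $\rho_*\in\mathcal R_L$ and $s=\pm1$. An \emph{$s$-arm of $F$ from
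$(\rho_*,I_j)$} is a finite sequence of sites in $\{\rho\le\rho_*\}$ such that:
\begin{enumerate}
\item the first site lies in $\{\rho_*\}\times I_j$, and consecutive sites are
at polar distance $h$;
\item the last site is at polar distance $\frac18$ from the first, and the
others are closer to the first;
\item $sF>0$ at every site of the sequence.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:lattice}
There is $c_1(L)>0$ such that, for all large $T$, the following holds with
probability at least $c_1(L)$. For each $\rho_*\in\mathcal R_L$ there is a sign
$s$ such that $\ft$ has an $s(-1)^j$-arm from $(\rho_*,I_j)$ for every
$0\le j\le N$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:arms} assuming Proposition \ref{prop:lattice}]
The arms in question use only sites with $-\frac18\le\varphi\le\frac58$. There
are $O(T^{120})$ of these. By \eqref{eq:close} and Chebyshev's inequality, with
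probability tending to $1$ we have $|f-\ft|\le T^{-60}$ at all of them. With
probability tending to $1$ the conclusions of Lemma \ref{lem:stable} also hold
for each of the finitely many $\rho_*\in\mathcal R_L$. For large $T$ these
events and that of Proposition \ref{prop:lattice} therefore hold together with
probability at least $c_1(L)/2$.

Join consecutive sites of the arm from $(\rho_*,I_j)$ by segments in the
coordinates $(\rho,\varphi)$. On the resulting path
\[
s(-1)^jf\ge-T^{-60}-ChT^5\ge-T^{-51}.
\]
Let $\gamma_j$ be the path that Lemma \ref{lem:stable}(2) produces from it. It
lies in $B(o,\rho_*)$ and satisfies (3). It satisfies (1) as soon as
$C/T\le1/(2L)$. Its endpoints are at polar distance $\frac18+O(1/T)$. On the
other hand, $S\ge\sin0.7>\frac12$ on the ball of radius $1/20$ about its
starting point, so every point of that ball is within polar distance
$\frac1{10}$ of the centre. This gives (2).
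\end{proof}

\subsection{Proof of Proposition \ref{prop:lattice}}

For a function $F$ on the sites, let
\[
\Phi(F)=\{(\rho_*,s)\in\mathcal R_L\times\{\pm1\}:\ F\text{ has an $s$-arm from }(\rho_*,I_0)\}.
\]
This depends only on the values of $F$ at sites with
$-\frac18\le\varphi\le\frac14$, and it takes at most $4^{L}$ values. Put
\[
F_j(\rho,\varphi)=(-1)^j\,\ft(\rho,\varphi+j/L),\qquad X_j=\Phi(F_j).
\]
Thus $(\rho_*,s)\in X_j$ exactly when $\ft$ has an $s(-1)^j$-arm from
$(\rho_*,I_j)$.

We first show that $(X_j)$ is a block factor whose length does not depend on
$T$. For $i\in\Z$ let $U_i$ be the vector, indexed by the sites with
$|\varphi|\le5$, with entries
\[
U_i(\rho,\varphi)=(-1)^i\int_{Y\times I_i}\widetilde q(\rho,y,t-i/L-\varphi)\,dW(y,t).
\]
These vectors use disjoint parts of the noise, so they are independent. They are
centred Gaussian with a covariance that does not depend on $i$, so they are
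identically distributed. Since $\widetilde q$ vanishes for $|u|\ge3$, for
$-\frac18\le\varphi\le\frac14$ we have
\[
F_j(\rho,\varphi)=\sum_{i=-4L}^{4L-1}(-1)^i\,U_{j+i}(\rho,\varphi-i/L).
\]
Hence $X_j=G(U_{j-4L},\ldots,U_{j+4L-1})$, with a function $G$ that does not
depend on $j$. Both $G$ and the law of $U_i$ depend on $T$, but the bound in
Lemma \ref{lem:runs} depends on neither. We conclude that
\begin{equation}\label{eq:run}
\prob\{X_0=\cdots=X_N\}\ge p(8L,4^L,N)=:c_1(L).
\end{equation}

Next we show that almost surely, for each $\rho_*\in\mathcal R_L$, the field
$\ft$ has an arm of some sign from some $(\rho_*,I_j)$ with $0\le j\le N$. Let
$n=1/(8h)$, which is an integer. In the triangle $a,b\ge0$, $a+b\le3n$, colour
$(a,b)$ by the sign of $\ft(\rho_*-ah,bh)$ if $a\le n$, and arbitrarily
otherwise. By Lemma \ref{lem:Y}, a connected set of one colour contains a point
$(0,b_0)$, a point with $b=0$, and a point with $a+b=3n$. If $b_0\ge n$, the
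second point is at sup-distance at least $n$ from the first. If $b_0<n$, the
third one is. Follow a path in this set from $(0,b_0)$ until it first reaches
sup-distance $n$. This is an arm, and it starts at an angle
$b_0h\in[0,\frac38]\subseteq I_0\cup\cdots\cup I_N$.

So for each $\rho_*$ there are $s$ and $j\le N$ with $(\rho_*,s)\in X_j$. On the
event in \eqref{eq:run}, the same pair belongs to $X_j$ for every $0\le j\le N$.
This is the assertion of the proposition. \qed

\section{Proof of Theorem \ref{thm:main}: from arms to nodal arcs}\label{sec:proof}

\subsection{A nodal arc between two arms}

Let $D=B(o,\rho_*)$ with $\frac34\le\rho_*\le1$, and suppose that $0$ is a
regular value of $f$ and of $f|_{\partial D}$. Then each component of
$V(f)\cap D$ is either a closed curve in the interior of $D$ or a
\emph{cross-cut}, that is, an arc that meets $\partial D$ exactly in its two
endpoints. Each zero of $f$ on $\partial D$ is an endpoint of exactly one
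cross-cut.

\begin{lemma}\label{lem:between}
Let $B$ be a ball of radius $1/40$, and let $\sigma$ be an arc of
$\partial D\cap B$. Suppose that its endpoints are the starting points of two
paths in $D$ that leave $B$, with $f>0$ on one of them and $f<0$ on the other.
Then some cross-cut of $V(f)\cap D$ has an endpoint in $\sigma$ and leaves $B$.
\end{lemma}

\begin{proof}
The number of zeros of $f$ on $\sigma$ is odd, so some cross-cut $\Gamma$ has
exactly one endpoint in $\sigma$. Suppose that $\Gamma\subseteq B$. The set
$\partial D\cap B$ is an arc. Let $\sigma'$ be its subarc between the endpoints
of $\Gamma$. Then $\Gamma$ cuts $D$ in two, and the piece bounded by the Jordan
curve $\Gamma\cup\sigma'$ lies in $B$. Now $\sigma'$ contains an endpoint of
$\sigma$. The path from that point stays in $D$ and leaves $B$, so it meets
$\Gamma$. This is impossible, since $f$ does not vanish on that path.
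\end{proof}

\begin{proposition}\label{prop:arcs}
Let $k\ge1$, $0<\epsilon<r_0$ and $L\ge(3k+3)/\epsilon$. Almost surely on the
event of Theorem \ref{thm:arms}, the following holds for every
$x=(\rho,\varphi)$ with $\frac34\le\rho\le1$ and $0\le\varphi\le\frac13$. With
$\rho_*=\lceil L\rho\rceil/L$ and $D=B(o,\rho_*)$, there are $k$ disjoint nodal
arcs in $D$ joining $\partial D\cap B(x,\epsilon)$ to $\partial B(x,r_0)$.
\end{proposition}

\begin{proof}
Put $j_m=\lfloor L\varphi\rfloor+3m$ for $0\le m\le k$. These indices are at
most $(\frac13+\epsilon)L\le N$. By Theorem \ref{thm:arms}(1) the starting
angles of the paths $\gamma_{j_m}$ increase strictly with $m$, and they are
within $(3k+2)/L$ of $\varphi$. Since $S\le1$ on $D$, the arcs
$\sigma_1,\ldots,\sigma_k$ of $\partial D$ between consecutive starting points
lie in $B(x,\epsilon)$. The signs of $f$ on consecutive paths are opposite,
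because $3$ is odd. Each path leaves $B=B(x,1/40)$, because
$1/20-\epsilon>1/40$.

By Lemma \ref{lem:between}, each $\sigma_m$ contains an endpoint $z_m$ of a
cross-cut that leaves $B$. The $z_m$ are distinct, since $f$ does not vanish at
the ends of $\sigma_m$. Follow the cross-cut from $z_m$ until it first meets
$\partial B(x,r_0)$. Two of the arcs so obtained are disjoint if they lie on
different cross-cuts. If they lie on the same cross-cut, they start from its
opposite ends, and a point outside $B$ lies between them. So they are disjoint
in this case too.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

By isometry invariance we may place $x_0$ where we like.

For (1), take $x_0=(\frac78,\frac3{16})$ in polar coordinates. Every point of
$B(x_0,r_0)$ is within polar distance $2r_0$ of $x_0$, so it lies in the range
of Proposition \ref{prop:arcs}. The claim follows with $c=c(L)$, where $L$ is
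any multiple of $8$ with $L\ge(3k+3)/\epsilon$.

For (2), take $x_0=o$ and $D=B(o,1)$. Apply Proposition \ref{prop:arcs} at the
point $x=(1,0)$, with $2k$ in place of $k$ and with $\epsilon=1/200$. Its proof
gives $2k$ distinct points of $B(x,\epsilon)$, each an endpoint of a cross-cut
that leaves $B(x,1/40)$. There are therefore at least $k$ distinct cross-cuts of
diameter at least $1/40-1/200=r_0$. Each lies on the boundary of two nodal
domains in $D$, and these have diameter at least $r_0$ as well. Form the graph
whose edges are these $k$ cross-cuts and whose vertices are the adjacent
domains. It has no cycles, since each cross-cut separates $D$. Hence it has more
than $k$ vertices. \qed

\subsection{Proof of Corollary \ref{cor:plane}}

Part (1) is Theorem \ref{thm:main}(1) in case (P), with $\epsilon=r_0/K$ and
$T=KR/r_0$.

For (2), use the same $\epsilon$ and $T$, and apply Proposition \ref{prop:arcs}
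at $x=(1,0)$. The arcs lie in the unit disc, and hence in the half-plane that
supports it at $x$. An isometry takes $x$ to the origin and this half-plane to
the upper one.

For (3), put $\delta=r_0/2$ and fix $b$ with $ab<\delta<b$. Say that an arc
\emph{crosses} an $ab\times b$ rectangle if it has a subarc inside the rectangle
joining the two sides of length $b$.

An arc joining $B(0,\delta)$ to $\partial B(0,r_0)$ has a subarc in $B(0,r_0)$
of diameter exactly $\delta$. Shortening it further, we may assume that its
endpoints are at distance $\delta$. It then lies in a square of side $\delta$
and joins two opposite sides. Consider the concentric $ab\times b$ rectangle
whose sides of length $b$ are parallel to these two. Since $ab<\delta<b$, it is
crossed by every arc that joins these sides within the square, and the same is
true for all sufficiently nearby congruent squares. The squares of side $\delta$
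that meet $B(0,r_0)$, with a marked pair of opposite sides, form a compact set.
So there is a deterministic list of $n=n(a)$ rectangles of size $ab\times b$
such that every arc from $B(0,\delta)$ to $\partial B(0,r_0)$ crosses one of
them.

By Theorem \ref{thm:main}(1), with probability at least $c(nk,\delta)$ there are
$nk$ disjoint nodal arcs of $f$ of this kind, and then some rectangle of the
list is crossed by $k$ of them. By isometry invariance, all the rectangles have
the same probability of being crossed by $k$ disjoint nodal arcs. That
probability is therefore at least $c(nk,\delta)/n$. Taking $T=R/b$ gives (3).
\qed

\end{document}
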